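\documentclass{article}
\usepackage[left=3cm, top=2cm, right=3cm, bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cost}{\operatorname{cost}}
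\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\begin{center}
{\LARGE\bf Nearly Fuchsian and Hitchin surface subgroups\\[2mm] of higher rank lattices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We study closed surface subgroups of lattices, uniform or not, in simple Lie groups of higher rank.
Let $H$ be a copy of $\PSL(2,\R)$ with finite centraliser in such a group.
Our main result is that every lattice contains Zariski dense closed surface subgroups that are arbitrarily close to being conjugate into $H$, under a mild condition on the weights of $H$ when the lattice is non-uniform.
It follows that every lattice in a split simple group of rank at least two contains a Zariski dense Hitchin subgroup. This includes $\SL(2n,\Z)$ and $\Sp(2n,\Z)$ for all $n\geq2$.
\end{abstract}

\bigskip
\tableofcontents
\bigskip

\section{Introduction}

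Our main result, Theorem~\ref{thm:main}, takes some Lie theory to state, so we begin with what it says about integer matrices.

\begin{thm}\label{thm:sample}
For all $n\geq3$ and $k\geq2$, each of the groups $\SL(n,\Z)$ and $\Sp(2k,\Z)$ contains the image of a Zariski dense Hitchin representation of a closed surface group.
\end{thm}

A representation of a closed surface group into a split real Lie group is \emph{Hitchin} if it can be deformed to a Fuchsian representation followed by the principal embedding of $\SL(2,\R)$. For $\SL(n,\R)$ and $\Sp(2k,\R)$ the principal embedding is the irreducible one.
Theorem~\ref{thm:sample} is due to Long, Reid and Thistlethwaite for $\SL(3,\Z)$ \cite{LRT}, and to Long and Thistlethwaite in dimension four and in odd dimensions \cite{LT4,LTodd}; see also \cite{Zshornack}.
Audibert found Zariski dense Hitchin subgroups in many other lattices, by bending Fuchsian subgroups that exist for arithmetic reasons \cite{Aud1,Aud2}.
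Zariski dense surface subgroups of $\SL(n,\Z)$ were obtained for all $n\geq3$ from reflection groups in \cite{ADLM}.
As far as we know, for even $n\geq6$ it was open whether $\SL(n,\Z)$ contains any Hitchin subgroup at all.

There is also a dynamical source of surface subgroups.
Kahn and Markovi\'c found nearly Fuchsian surface subgroups in every uniform lattice of $\PSL(2,\mathbb{C})$ \cite{KM12}.
Hamenst\"adt extended this to most rank one groups \cite{Ham}, and Kahn, Labourie and Mozes to uniform lattices in a large class of semisimple groups \cite{KLM}.
The latter work needs a \emph{flip assumption}, which holds for principal embeddings into complex groups and fails for principal embeddings into split real groups.
Kahn and Wright treated non-uniform lattices in $\PSL(2,\mathbb{C})$ \cite{KW}.
In the introduction to that paper they pose the general question of whether a lattice contains surface subgroups that are close to lying in a given copy of $\PSL(2,\R)$, and they single out $\SL(n,\R)$ and non-uniform lattices.
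This is the question that we address.

\subsection{Nearly Fuchsian subgroups}

Let $H\cong\PSL(2,\R)$ be a subgroup of $G$, and let $K_0=\mathrm{PSO}(2)\leqslant H$. The cosets of $H$ foliate $G/K_0$ by hyperbolic planes.
For a torsion-free lattice $\Gamma$, a closed leaf in $\Gamma\backslash G/K_0$ gives a surface subgroup that is conjugate into $H$.
An \emph{$\epsilon$-surface} is an immersed surface whose tangent planes are within $\epsilon$ of the leaves (see Definition~\ref{defn:epsurface}).

\begin{thm}\label{thm:main}
Let $G$ be a connected simple Lie group with trivial centre and real rank at least two. Let $H\cong\PSL(2,\R)$ be a subgroup with finite centraliser, and let $\Gamma\leqslant G$ be a torsion-free lattice.
If $\Gamma$ is non-uniform, assume that the Lie algebra of $G$ has an irreducible $H$-summand of dimension at least seven.

Then for every $\epsilon>0$ there is a closed $\epsilon$-surface $\Sigma\to\Gamma\backslash G/K_0$ of genus at least two such that $\pi_1\Sigma\to\Gamma$ is injective, Anosov, and has Zariski dense image.
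If $G$ is split and $H$ is principal, then this representation is Hitchin.
\end{thm}

\begin{cor}\label{cor:Hitchin}
Every lattice in a connected, centre-free, split simple real Lie group of rank at least two contains the image of a Zariski dense Hitchin representation.
\end{cor}

In Section~\ref{sec:counter} we show that some hypothesis on $H$ is needed in Theorem~\ref{thm:main}.
We do not know whether the condition on dimensions can be removed, and our method gives no bound on the genus.

\subsection{Summary of the proof}

The plan comes from Shepherd and Woodhouse's version of Leighton's Theorem for graphs with fins \cite[Section 4]{SW}, which builds on \cite{BK,Woodhouse}.
They assemble a compact space from local pieces, and solve the Gluing Equations by weighting the pieces with Haar measure.
The Haar solution spreads itself evenly, as a product, over all pairs of fins, and this is what lets them solve a second gluing problem that they could not otherwise control.
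Finally they pass to covers so that the boundary curves match.
Haar measure was also used by Bowen to find free groups in lattices \cite{Bowen}.

We fix a closed curve $\cC$ that is almost a geodesic in a leaf. Our pieces are hexagons with three sides on $\cC$, and we glue them along the other three sides, which we call \emph{edges}.
A Haar random ideal triangle in a leaf gives a hexagon: follow each of its spikes for a long time $\ell$, then steer the three spikes independently onto $\cC$.
Triangles with long legs were used in a similar way in \cite{KM08}.
The resulting weights only solve the Gluing Equations approximately, and most of our work goes into removing the error.

We do this by duality. First we show that every edge can be traded for edges in a fixed finite set $F$, by attaching pieces to it.
If the Gluing Equations could not be solved, there would then be a non-zero functional $\varphi$ on $\R^F$ that extends to be non-negative on boundaries of pieces.
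The Haar weights show that $\varphi$ is almost zero on the boundary of a typical hexagon.
Since these weights have a product form, they control every configuration whose vertices have been randomised independently, and a homological argument gives $\varphi=0$.
This step takes the place of the flip assumption of \cite{KLM} and of the good pants homology of \cite{KM15}. It is in the spirit of Bavard duality and of Calegari's work on immersed surfaces \cite{Bavard,Calegari}.

For a non-uniform lattice, trading an edge that lies far out in the cusp is expensive. The surface that we attach plays the role of the umbrellas of \cite{KW}, and we need its size to be integrable.
A leaf branches at rate $e^t$, so it is enough to have a height function whose average contracts faster than $e^{-t}$.
Height functions of this kind go back to \cite{EMM}. We build ours from Oh's bounds on matrix coefficients \cite{Oh}, with no reduction theory.
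The hypothesis on dimensions makes these bounds integrable over $H$, as for the tempered subgroups of Margulis \cite{Margulis}.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} contains the geometry of frames and the height function.
In Section~\ref{sec:pieces} we define the pieces and the Gluing Equations.
In Section~\ref{sec:finite} we reduce to finitely many edges, and in Section~\ref{sec:solve} we solve the equations.
The theorems above are deduced in Section~\ref{sec:closed}, and Section~\ref{sec:counter} gives a counterexample for other subgroups $H$.

\bigskip
\section{Preliminaries}\label{sec:prelim}

Fix $G$, $H$ and $\Gamma$ as in Theorem~\ref{thm:main}. Put $X=\Gamma\backslash G$, with its Haar probability measure, and $Y=G/K_0$.

\subsection{Frames and leaves}

\begin{notation}
We let $H$ act on the upper half-plane, and write
\[
a_t=\exp(t\sh):z\mapsto e^tz,\qquad \exp(x\se):z\mapsto z+x,\qquad \iota:z\mapsto-1/z,\qquad \rho:z\mapsto 1/(1-z).
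\]
Thus $\rho$ cycles the vertices of the ideal triangle $(\infty,0,1)$. Put $A=\{a_t\}$.
The eigenvalues of $\operatorname{ad}\sh$ on the Lie algebra $\fg$ are integers, because $H\cong\PSL(2,\R)$; denote the eigenspaces by $\fg_j$.
Let $N$ and $N^-$ be the connected subgroups with Lie algebras $\bigoplus_{j>0}\fg_j$ and $\bigoplus_{j<0}\fg_j$. Let $L$ be the centraliser of $A$, and let $P=LN$.
Let $\fm$ be the orthogonal complement of $\sh$ in $\fg_0$ for the Killing form.
\end{notation}

Choose a Cartan involution that preserves $H$ and whose maximal compact subgroup $K$ contains $K_0$.
It gives left invariant metrics on $G$, $Y$ and $G/K$. We scale them so that the \emph{leaves} $gH/K_0\subset Y$ have curvature $-1$.
The leaves are oriented, and they project isometrically to totally geodesic planes in $G/K$.
We write $B_r$ for the open $r$-ball about $1\in G$.

We call elements of $G$ \emph{frames}. A frame $g$ is a unit vector tangent to a leaf, the geodesic flow is $g\mapsto ga_t$, and the opposite vector is $g\iota$.
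The flow is mixing on $X$ by the Howe--Moore Theorem.
For $t\geq0$, the map $\Ad(a_{-t})$ contracts the Lie algebra of $N$ by at least $e^{-t}$, and $\Ad(a_t)$ does the same for $N^-$.
Since $N^-P$ is a neighbourhood of $1$, it follows that
\begin{equation}\label{straighten}
B_\eta\,a_T\,B_\eta\subset (N^-\cap B_{O(\eta)})\,a_T\,(P\cap B_{O(\eta)})
\end{equation}
for all $T\geq0$ and small $\eta$.
Unless we say otherwise, the constants in $O(\cdot)$ depend only on $G$ and $H$.

\subsection{Nearly Fuchsian surfaces}

\begin{defn}($\epsilon$-surface)\label{defn:epsurface}\\
An \emph{$\epsilon$-surface} is a map from an oriented surface, possibly with boundary, to $Y$ or $\Gamma\backslash Y$, such that:
\begin{enumerate}
\item it is a piecewise $C^1$ immersion, and its oriented tangent planes make an angle of at most $\epsilon$ with the oriented leaves;
\item near each point, the nearest point projection to the leaf through that point is injective.
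\end{enumerate}
\end{defn}

We will quote two sets of results.
The first is due to Kapovich, Leeb and Porti \cite{KLP}. A path in $G/K$ that is a Morse quasigeodesic with given constants on all intervals of a sufficiently large length is globally a Morse quasigeodesic, with uniform constants. Uniform Morse rays have endpoints in $G/P$, which depend continuously on the ray. A group whose orbit map sends geodesics to uniform Morse quasigeodesics is hyperbolic and $P$-Anosov.

The second concerns split $G$ and principal $H$. The positive triples of flags form a union of components of the space of pairwise transverse triples, and they include the triples on the boundary circle of a leaf.
A continuous map from the circle that sends triples to positive triples is positive \cite{GLW}, and a closed surface group with a positive equivariant boundary map is Hitchin \cite{FG}.

\begin{prop}\label{prop:localglobal}
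If $\epsilon$ is small enough, then a closed connected $\epsilon$-surface $\Sigma\to\Gamma\backslash Y$ has genus at least two, and $\pi_1\Sigma\to\Gamma$ is injective and $P$-Anosov. It is Hitchin if $G$ is split and $H$ is principal.
\end{prop}
\begin{proof}
Give the universal cover $\widetilde\Sigma\to Y$ its induced length metric, which is complete. Fix $R$ and a point $z\in\widetilde\Sigma$.
As $\epsilon\to0$, the $R$-ball about $z$ maps within $o(1)$ of the leaf through $z$, by Gronwall's inequality.
Projection to this leaf is a local homeomorphism that changes lengths by a factor $1+o(1)$.
Lifting radial paths gives a section over the disc of radius $R/2$, whose image contains the ball of radius $R/3$.
So a geodesic of length $R/10$ through $z$ is within $o(1)$ of a geodesic in a leaf.

The images in $G/K$ of geodesics of $\widetilde\Sigma$ are therefore locally Morse, with fixed constants and at a scale as large as we please. Hence they are uniform Morse quasigeodesics.
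The same holds for the rays in $\widetilde\Sigma$ obtained by repeatedly continuing along leaf geodesics, using the sections above. In particular $\Sigma$ is not a sphere.
So $\pi_1\Sigma$ is an infinite hyperbolic group and is $P$-Anosov. The kernel is finite, hence trivial.

Now let $G$ be split and $H$ principal. Take three rays of the above kind that leave $z$ at mutual angles $2\pi/3$.
As $\epsilon\to0$ their endpoints converge, up to the action of $G$, to a triple on the boundary of a leaf. So the limit curve contains a positive triple.
The limit curve is continuous and transverse, so all of its triples are positive, and the representation is Hitchin.
\end{proof}

\subsection{Connections and triangles}

Fix a smooth monotone function $\beta:\R\to[0,1]$ that vanishes on $(-\infty,-1]$ and satisfies $\beta(-t)=1-\beta(t)$.

\begin{defn}(Connection)\\
A \emph{connection} $e=(u,v,\sigma)$ consists of frames $u,v$ and a number $\sigma\in\R$ such that
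\[
vn'=un\,\iota\, a_T\exp(\mu)
\]
for some $n,n'\in N$, $T\in\R$, and $\mu$ in a fixed small ball of $\fm$.
By the Bruhat decomposition these are unique and depend smoothly on $u^{-1}v$.
We call $T$ the \emph{length}, $\mu$ the \emph{drift}, $n$ and $n'$ the \emph{offsets} at $u$ and $v$, and $T/2+\sigma$ and $T/2-\sigma$ the \emph{arms} at $u$ and $v$.
The \emph{axis} of $e$ is the path
\[
e(t)=un\,\iota\, a_t\exp\big(\beta(t-T/2-\sigma)\mu\big),
\]
and its \emph{centre} is $e(T/2+\sigma)$. We often leave $\sigma$ out of the notation.
\end{defn}

So the axis consists of two flow lines, one in $uAN$ and one in $vAN$, joined by a small twist at the centre.
These flow lines and the drift depend only on the cosets $uAN$ and $vAN$.
The reversed connection $\bar e=(v,u,-\sigma)$ has drift $\mu^*=-\Ad(\iota)\mu$, which has the same norm as $\mu$, and its axis traces the same curve in $Y$ backwards.

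\begin{defn}(Regular triangle)\\
A \emph{triangle} $\tau$ consists of three connections $(v_0,v_1)$, $(v_1,v_2)$, $(v_2,v_0)$, and $\partial\tau$ is their formal sum.
It is \emph{$\theta$-regular} if there is a frame $g$ such that $v_i\in g\rho^iB_\theta AN$ for each $i$, and the three centres project to within distance $10$ of $gK_0$.
\end{defn}

The drifts of a $\theta$-regular triangle are $O(\theta)$. Within a bounded distance of $g$, its axes are $O(\theta)$-close in $C^1$ to the sides of the ideal triangle $g(\infty,0,1)$.
The next lemma is the only place where we use that $H$ has finite centraliser.

\begin{lem}\label{lem:onedrift}
For small $\mu\in\fm$ there are frames $v_i\in\rho^iB_{O(|\mu|)}$ such that $(v_0,v_1)$, $(v_1,v_2)$ and $(v_2,v_0)$ have drifts $\mu$, $0$ and $0$.
\end{lem}
\begin{proof}
By the implicit function theorem, it suffices to show that the three lengths and drifts define a submersion at $v_i=\rho^i$.
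Let $A_{ij}\leqslant H$ be the group of translations along the side $ij$ of the ideal triangle. Let $\mathfrak{l}_{ij}\subset\fg$ be its centraliser, and let $\pi_{ij}:\fg\to\mathfrak{l}_{ij}$ be the orthogonal projection for the Killing form.
Put $v_i=\exp(Z_i)\rho^i$. To first order, $T\sh+\mu$ changes on the side $ij$ by $\pi_{ij}(Z_j-Z_i)$, where we identify $\mathfrak{l}_{ij}$ with $\fg_0$ using a frame along that side.

Suppose that $(W_{01},W_{12},W_{20})$, with $W_{ij}\in\mathfrak{l}_{ij}$, is orthogonal to the image of the derivative.
Then $\sum\langle W_{ij},Z_j-Z_i\rangle=0$ for all $Z_0,Z_1,Z_2$, so $W_{01}=W_{12}=W_{20}$.
This vector is fixed by $A_{01}$ and $A_{12}$, which generate $H$, so it is zero.
\end{proof}

\subsection{A height function}

Let $\alpha$ be the highest restricted root of $G$, and let $\lambda(g)$ be the Cartan projection of $g$.
The following is a weak form of Oh's theorem, for the strongly orthogonal system $\{\alpha\}$.

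\begin{thm}(Oh \cite[Theorem 1.1]{Oh})\label{thm:Oh}\\
For each $\theta<1/2$ there is a constant $C$ such that $|\langle\pi(g)\xi,\xi'\rangle|\leq Ce^{-\theta\alpha(\lambda(g))}$ for all $g\in G$, whenever $\pi$ is a unitary representation of $G$ with no non-zero invariant vector and $\xi,\xi'$ are $K$-invariant unit vectors.
\end{thm}

\begin{prop}\label{prop:height}
There is a proper integrable function $V:X\to[1,\infty)$, with $\log V$ Lipschitz, such that for each compact $Q\subset G$ there is a constant $C$ with
\begin{equation}\label{contract}
\int_QV(xga_s)\,dg\leq C\big(e^{-5s/4}V(x)+1\big)\qquad\text{for all }x\in X,\ s\geq0.
\end{equation}
The same inequality holds for the integral over $N^-\cap B_{1/2}$ with its Haar measure.
\end{prop}
\begin{proof}
If $\Gamma$ is uniform take $V=1$. Otherwise our hypothesis says that $\alpha(\sh')\geq3$, where $\sh'$ is the dominant conjugate of $\sh$.

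Fix a compact bi-$K$-invariant set $Q_0\supset B_1$, and let $S_t$ be the operator that averages a function on $X$ over right translates by $Q_0a_tQ_0$.
By Theorem~\ref{thm:Oh}, its norm on functions of mean zero in $L^2(X)$ is $O(e^{-1.4t})$.
Choose a compact $K$-invariant subset of $X$ whose complement $U$ has measure at most $e^{-3t}$.
If $t$ is large, then $\mathbf{1}_US_t$ has norm at most $\frac12e^{-4t/3}$ on all of $L^2(X)$.
Take a proper $K$-invariant function $W\geq1$ in $L^2(X)$, and set
\[
V_0=\sum_{k\geq0}\big(e^{4t/3}\mathbf{1}_US_t\big)^kW\in L^2(X).
\]
Then $V_0=W+e^{4t/3}\mathbf{1}_US_tV_0$. The function $S_tV_0$ is bounded on the compact set $X-U$, so
\begin{equation}\label{onestep}
S_tV_0\leq e^{-4t/3}V_0+C.
\end{equation}
Let $V$ be the convolution of $V_0$ with the probability density proportional to $e^{-Dd(gK,K)}$, where $D$ exceeds the growth rate of $G/K$.
Then $V\geq1$ is proper and square integrable, and $\log V$ is $D$-Lipschitz.
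Bi-$K$-invariant convolution operators commute, so $V$ also satisfies (\ref{onestep}).

Let $R_tV(x)$ be the average of $V(x\nu a_t)$ over $\nu\in N^-\cap B_1$.
The set $(N^-\cap B_1)a_t(P\cap B_1)$ lies in $Q_0a_tQ_0$, and both sets have volume comparable to $e^{\kappa t}$, where $\kappa=\sum_{j>0}j\dim\fg_j$.
Hence $R_tV\leq C_0S_tV$, where $C_0$ is independent of $t$ because $D$ is.
We choose $t$ so large that $C_0e^{-4t/3}\leq e^{-5t/4}$, and iterate to get $R_t^kV\leq e^{-5kt/4}V+C'$.

Now $R_t^kV(x)$ is an average of $V(x\nu_1\nu' a_{kt})$, where $\nu_1$ is uniform in $N^-\cap B_1$ and $\nu'$ is an independent element of $N^-\cap B_{1/2}$ (again taking $t$ large).
The law of $\nu_1\nu'$ dominates a fixed multiple of Haar measure on $N^-\cap B_{1/2}$. This proves the last sentence of the proposition for $s=kt$, and so for all $s$.
Finally, $Q$ is covered by finitely many sets $g(N^-\cap B_{1/2})(P\cap B_1)$, and $a_{-s}(P\cap B_1)a_s$ stays bounded. This gives (\ref{contract}).
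\end{proof}

We also regard $V$ as a $\Gamma$-invariant function on frames.

\bigskip
\section{Pieces and Gluing Equations}\label{sec:pieces}

Fix $\epsilon$ small enough for Proposition~\ref{prop:localglobal}. We use constants $\epsilon\gg\epsilon_0\gg\epsilon_1\gg\delta$.
Here $\epsilon_0$ is chosen after Lemma~\ref{lem:filling}. Then $\epsilon_1$ is chosen so that each quantity below of size $O(\epsilon_1)$ is less than $\epsilon_0/2$, and $\delta$ so that each quantity of size $O(\delta)$ is less than $\epsilon_1/2$.
Constants called $C$ may depend on all of these, on $\Gamma$, and on the curve that we choose next.

\subsection{Vertices and edges}

By mixing, there are a frame $b$, a large integer $q$ and $1\neq\gamma\in\Gamma$ with $\gamma b\in ba_qB_\delta$.
So there is a smooth path of frames $b(t)$ such that:
\begin{itemize}
\item $b(t+q)=\gamma b(t)$;
\item $b(t)^{-1}b'(t)=\sh+O(\delta)$;
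\item $b(t)=b(j)a_{t-j}$ whenever $j\in\Z$ and $|t-j|\leq1/4$.
\end{itemize}
Let $\cC:\R/q\Z\to\Gamma\backslash Y$ be the resulting closed curve. Note that the reversed path $b(-t)\iota$ has the same properties, with $\gamma^{-1}$ in place of $\gamma$.

\begin{defn}(Vertices and edges)\\
Let $c_j\in b(j)H$ be the frame at distance $10$ to the left of $b(j)$ that points perpendicularly towards it.
A \emph{vertex} is a $\Gamma$-translate of some $c_j$; it comes with the corresponding lift of $\cC$.
A \emph{$\theta$-edge} is a connection $(u,v,\sigma)$ between vertices such that:
\begin{enumerate}
\item $\sigma\in\frac12\Z$, both arms are at least $30$, and the drift has norm at most $\theta$;
\item each offset has the form $\exp(x\se+\xi)$ with $|x|\leq1$, $\xi\perp\se$ and $|\xi|\leq\theta$.
\end{enumerate}
It is \emph{standard} if it is an $\epsilon_1$-edge, $u,v\in\Gamma c_0$, both arms are at least $1/\delta$, and both offsets have $|x|,|\xi|\leq\delta$.
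\end{defn}

Each edge $e$ determines a smooth arc in $Y$ with its ends on lifts of $\cC$.
Take the curve $e(t)K_0$ for $0\leq t\leq T$. At an end with vertex $v$ and offset $\exp(x\se+\xi)$, continue along the \emph{landing path}
\begin{equation}\label{landing}
t\mapsto v\exp\big(x\se+(1-\beta(t-1))\xi\big)a_tK_0,\qquad t\geq0.
\end{equation}
For $t\geq2$ this is a geodesic in the leaf of $v$. Near time $10$ it meets the lift of $\cC$ almost perpendicularly, from the left, and there we stop.

\subsection{Pieces}

\begin{defn}(Piece)\\
A \emph{piece} is a hexagonal $\epsilon$-surface in $Y$ whose sides are alternately arcs of $\epsilon_0$-edges and positively directed segments of the lifts of $\cC$ on which those arcs end. We require its six angles to be less than $\pi$.
Its \emph{boundary} is the formal sum of its three edges.
\end{defn}

\begin{lem}\label{lem:filling}
Let $\theta\geq\delta$ be small. Three $\theta$-edges bound such a hexagon, with $O(\theta)$ in place of $\epsilon$, in each of the following cases.
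\begin{enumerate}
\item They form a $\theta$-regular triangle.
\item They are $(w,c_j)$, $(c_{j+1},w')$ and $(w',w)$, where the arms at $c_j$ and $c_{j+1}$ are at most $50$, the centre of $(w',w)$ projects to within $10$ of $b(j)K_0$, and $w,w'$ project to distance at least $100$ from $b(j)K_0$.
\end{enumerate}
In case (2), the conditions on the first two edges already force $(w',w)$ to have drift $O(\theta)$.
\end{lem}
\begin{proof}
Each case has a model in a leaf. In (1) it is an ideal triangle.
In (2) it is the region bounded by a geodesic segment of length close to $1$, two almost perpendicular rays leaving it on the left, and the geodesic joining their endpoints.
The cosets $wAN$ and $w'AN$ are $O(\theta)$-close to those of the two rays, which proves the last sentence.

Cut off the spikes of the model along horocycles, at distance $15$ from $gK_0$ in (1), and at distance $70$ from $b(j)K_0$ in (2).
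The cuts lie beyond the twists in the axes and before the vertices. What is left is a \emph{core}, whose shape ranges over a compact family.

Consider the spike at a vertex $v$. Beyond the cut, the two axes that run into it are flow lines in $vAN$.
So they are $ga_t$ and $g\exp(\zeta)a_t$ for some frame $g$ at the cut, where $\zeta$ lies in the Lie algebra of $N$.
By comparison with the model, $\zeta=r(\se+O(\theta))$ with $r\neq0$.
We fill the spike with the strip $(y,t)\mapsto g\exp(y\zeta)a_tK_0$, where $0\leq y\leq1$.
Its tangent planes are spanned by $\sh$ and
\[
\Ad(a_{-t})\zeta=re^{-t}(\se+O(\theta)).
\]
This estimate is uniform in $t\geq0$, because every weight in $N$ is at least $1$.

The strip reaches $vN$ along a path $v\exp(x(y)\se+\xi(y))$ that joins the two offsets. Here $\xi=O(\theta)$, $x'\neq0$ and $|\xi'|=O(\theta)|x'|$.
So the landing paths (\ref{landing}) from its points sweep out a further $O(\theta)$-surface, which ends on a segment of the lift of $\cC$.
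The surface is on the left of this segment, so the segment is positively directed.

The paths $g\exp(y\zeta)K_0$, the unused parts of the arcs, and in case (2) a segment of $\cC$, form a closed curve.
Each of its sides is $O(\theta)$-close in $C^1$ to the corresponding side of the core.
Using a partition of unity, we extend this to an $O(\theta)$-small $C^1$ perturbation of the core. The perturbed core and the strips form the hexagon.
\end{proof}

We choose $\epsilon_0$ so that Lemma~\ref{lem:filling} produces pieces when $\theta=\epsilon_0$. The pieces from case (2) will be called \emph{tiles}.

\subsection{The Gluing Equations}

A \emph{chain} is a finite real combination of $\Gamma$-orbits of $\epsilon_0$-edges, subject to $\bar e=-e$.
No edge is in the orbit of its reverse, since $\Gamma$ is torsion-free.

\begin{defn}(Gluing Equations)\\
Let $\omega$ be a non-negative weight function on finitely many $\Gamma$-orbits of pieces. The \emph{Gluing Equations} are
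\begin{equation}\label{gluing}
\sum_{\Pi}\omega(\Pi)\,\partial\Pi=0.
\end{equation}
They say that each orbit of edges has equal weights on its two sides.
Let $\cK$ be the convex cone of all chains $\sum\omega(\Pi)\partial\Pi$ with $\omega\geq0$. We write $z\preceq z'$ if $z'-z\in\cK$.
\end{defn}

So $z\preceq z'$ means that we can trade $z$ for $z'$ by attaching pieces. Sections~\ref{sec:finite} and~\ref{sec:solve} prove the following.

\begin{thm}\label{thm:solve}
Every standard edge lies in $\cK$.
\end{thm}

\bigskip
\section{Reducing to finitely many edges}\label{sec:finite}

The \emph{cost} of an edge $e$ of length $T$ is $\cost(e)=\int_0^TV(e(t))\,dt$. Note that $\cost(e)\geq T$.

\subsection{From frames to vertices}

\begin{defn}(Extension)\\
An \emph{$\eta$-extension} of a frame $x$ is a vertex $v=x\nu a_Tp\in\Gamma c_0$, where $\nu\in N^-\cap B_\eta$, $p\in P\cap B_\eta$, and $T\geq1/\eta$ is an integer.
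\end{defn}

\begin{lem}\label{lem:extension}
For each $\eta>0$ there is a constant $C(\eta)$ such that every frame $x$ has an $\eta$-extension with
\[
T\leq C(\eta)(1+\log V(x))\qquad\text{and}\qquad\int_0^TV(x\nu a_t)\,dt\leq C(\eta)V(x).
\]
We can choose $(v,T)$ to be a $\Gamma$-equivariant Borel function of $x$.
\end{lem}
\begin{proof}
Take $\eta'\ll\eta$. By Proposition~\ref{prop:height} there are an integer $s$ and a constant $V_1$ such that, whenever $V(x)>V_1$, some $\nu\in N^-\cap B_{\eta'}$ has $V(x\nu a_s)\leq V(x)/2$.
After at most $1+\log_2V(x)$ such steps we reach a frame $x'$ with $V(x')\leq V_1$.
The set $\{V\leq V_1\}$ is compact in $X$. So by mixing there is an integer $T_0\geq1/\eta$, independent of $x'$, such that $x'B_{\eta'}a_{T_0}B_{\eta'}$ meets $\Gamma c_0$.

Apply (\ref{straighten}) and move all the factors from $N^-$ to the left. They are contracted geometrically, so we get an $\eta$-extension.
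The path $x\nu a_t$ passes within bounded distance of the frames found at each step, and their heights halve, which gives the bounds.
There are countably many pairs $(v,T)$, so on a Borel fundamental domain we may take the first one that works.
\end{proof}

\begin{remk}\label{remk:extension}
Let $x$ be one end of a connection. Suppose that the offset at $x$ is bounded and the arm at $x$ is bounded below, so $xn=ga_s$, where $g$ is a frame near the centre, $n\in N$ is bounded and $s\geq0$.
Replace $x$ by an $\eta$-extension $v=x\nu a_Tp$. Since $\Ad(a_s)$ contracts $N^-$, we have $v\in gB_{O(\eta)}AN$.
So the drift and the central part of the axis change by $O(\eta)$, and so does the regularity of a triangle containing the connection.

The new axis stays within bounded distance of the old one as far as $x$, and within bounded distance of $x\nu a_t$ after that.
Its offset at $v$ is $O(\eta)+O(e^{-T})=O(\eta)$. The constants here depend on the bounds that we assumed.
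\end{remk}

\subsection{Combing an edge}\label{sec:comb}

Let $e=(u,v,\sigma)$ be an $\epsilon_1$-edge with length $T$ and drift $\mu$, such that $|\mu|/T=O(\delta)$ and both arms are at least $39$.
Let $n$ and $t_0$ be its offset and arm at $u$. We spread the drift along the edge by putting
\[
g_t=un\,\iota\,a_t\exp(t\mu/T).
\]
Let $r\in K_0$ be the rotation with $r(\infty)=1$. Put $w_k=g_{t_0+k}\,r$ for $k_-\leq k\leq k_+$, where $k_-$ and $k_+$ are the least and greatest integers with $k=0$ or $40\leq t_0+k\leq T-40$.
The \emph{comb} on $e$ consists of the triangles
\[
(u,w_0,v),\qquad (w_{k-1},w_k,v)\quad(k>0),\qquad (u,w_k,w_{k+1})\quad(k<0).
\]
If $\mu=0$ this is a triangulation of the ideal polygon with vertices $0$, $e^{t_0+k}$ and $\infty$ in a leaf.
We centre $(w_k,w_{k+1})$ at its midpoint. We centre $(u,w_k)$ so that its arm at $u$ is $t_0+k$, and $(w_k,v)$ so that its arm at $v$ is $T-t_0-k$.
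Adding the boundaries of the triangles to $e$ gives the path
\begin{equation}\label{combpath}
(u,w_{k_-})+(w_{k_-},w_{k_-+1})+\dots+(w_{k_+},v).
\end{equation}

\begin{lem}\label{lem:comb}
The following hold, even after moving each $w_k$ by at most $\delta$.
\begin{enumerate}
\item The triangles of the comb are $O(\epsilon_1)$-regular, and the connections in (\ref{combpath}) have drift $O(\delta)$.
\item Each offset at $u$ or $v$ differs from that of $e$ by a factor $\exp(x\se+\xi)$ with $|x|\leq e^{-30}$ and $\xi=O(\epsilon_1)$. For the first and last connections in (\ref{combpath}) we have $\xi=O(\delta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $t=t_0+k$ and translate by $g_t^{-1}$. We compare with the picture for $\mu=0$.
The frames $w_k$ and $w_{k\pm1}$ have moved by $O(\delta)$. The cosets $uAN$ and $vAN$ have moved by $O(t|\mu|/T)$ and $O((T-t)|\mu|/T)$.
These two errors are always $O(\epsilon_1)$. The first is $O(\delta)$ for $k=k_-$, and the second is $O(\delta)$ for $k=k_+$. This gives (1).

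At the level of $g_t$, the flow lines in $vAN$ that belong to $e$ and to $(w_k,v)$ differ by $\exp(\se)$, up to the same errors.
Flowing on to $v$ contracts this by at least $e^{t-T}\leq e^{-39}$. The argument at $u$ is symmetric, so (2) follows.
\end{proof}

\subsection{The cost of an edge}

\begin{prop}\label{prop:cost}
There is a finite set $F$ of $\Gamma$-orbits of edges, closed under reversal, and a constant $C$ such that:
\begin{enumerate}
\item each edge in $F$ is an $O(\delta)$-edge with ends in $\Gamma c_0$, arms at least $39$, and offsets with $|x|\leq1/2$;
\item for each standard edge $e$ there is a sum $z$ of at most $C\cost(e)$ edges of $F$ with $e\preceq z$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $e$ be a standard edge of length $T$. Let $m$ be a large integer, and put $s=m\log2$. The constants called $C$ are independent of $s$ until we fix it.

\emph{Subdividing.} Take the comb on $e$, and move the frames $w_k$ independently and uniformly at random by at most $\delta$.
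For each $k<k_+$, let $q_k$ be the frame that takes the unit tangent vector at the top of the geodesic from $0$ to $1$ to the centre of $(w_k,w_{k+1})$.
For $y\in[0,1]$, the frame $q_k\exp(y\se)\iota$ points down towards $y$ in the leaf of $q_k$.
The cosets $w_kAN$ and $w_{k+1}AN$ contain these frames for $y=0$ and $y=1$, up to right multiplication by elements of $L\cap B_{O(\delta)}$.
Such errors commute with $A$, so they have the same size at every scale.

Now bisect $[0,1]$ repeatedly, $m$ times, centring each new geodesic at its top. At a new dyadic point $y$ we use the frame $q_k\exp(y\se)\iota a_s$, and we replace each $w_k$ by $w_ka_s$.
This attaches $O(\delta)$-regular triangles to $(w_k,w_{k+1})$.
Let $x_0,\dots,x_l$ be all the frames obtained, in order. Consecutive ones are a bounded distance apart.

\emph{Bounding the heights.} The pair $(w_k,w_{k+1})$ has bounded density, and $w_k^{-1}q_k$ is a function of $w_k^{-1}w_{k+1}$.
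As $G$ is unimodular, $q_k$ has bounded density. Like $w_k$, it lies within bounded distance of $e(t_0+k)$.
So (\ref{contract}) bounds the expectation of each $V(x_i)$. There are $2^m=e^s$ frames for each $k$, so we can fix an outcome with
\begin{equation}\label{heightsum}
\sum_iV(x_i)\leq C\big(e^{-s/4}\cost(e)+e^sT\big).
\end{equation}

\emph{Passing to edges.} Replace each $x_i$ by a $\delta^2$-extension from Lemma~\ref{lem:extension}, and move each centre by at most $1/4$ so that $\sigma\in\frac12\Z$.
By Remark~\ref{remk:extension} and Lemma~\ref{lem:comb}, all our connections become $\epsilon_0$-edges and all our triangles are $\epsilon_0$-regular. So they give pieces, and
\[
e\preceq f+e_1+\dots+e_l+f',
\]
where $f$ and $f'$ are the edges at the two ends of $e$.
All the edges on the right are as in (1), and the $e_i$ are standard.
Lemma~\ref{lem:extension} shows that $\cost(e_i)$ is comparable to $V(x_i)$, and that the length of $e_i$ satisfies
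\begin{equation}\label{loglength}
T(e_i)\leq C(1+\log\cost(e_i)).
\end{equation}
By (\ref{heightsum}) we can now fix $s$ so large that
\begin{equation}\label{quarter}
\sum_i\cost(e_i)\leq\tfrac14\cost(e)+CT.
\end{equation}
The frames $x_0$ and $x_l$ are within bounded distance of $\Gamma c_0$, so $f$ and $f'$ have bounded length.

\emph{Iterating.} If $e$ itself satisfies (\ref{loglength}) and its cost exceeds some constant $C_1$, then (\ref{quarter}) is at most $\frac12\cost(e)$.
Let $F$ consist of all orbits of edges as in (1) whose length is at most a constant, chosen larger than $C_1$ and than the bound for $f$ and $f'$.
For these edges $u^{-1}v$ lies in a compact set, so $F$ is finite.
By induction on the cost, each $e_i$ can be traded for at most $4\cost(e_i)$ edges of $F$. Indeed, either $e_i\in F$, or one step produces two edges of $F$ together with edges of at most half the total cost.
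Now (2) follows from (\ref{quarter}), since $T\leq\cost(e)$.
\end{proof}

\bigskip
\section{Solving the Gluing Equations}\label{sec:solve}

Let $\mathcal{F}$ be the space of chains supported on $F$. It is enough to prove that $\mathcal{F}\subset\cK$.
Indeed, for a standard edge $e$, Proposition~\ref{prop:cost} gives $z\in\mathcal{F}$ with $-e\preceq z$, and then $e=(z+e)-z\in\cK$.

A convex cone that is a proper subset of a finite dimensional space lies in a half-space.
So we let $\varphi:\mathcal{F}\to\R$ be a linear functional that is non-negative on $\cK\cap\mathcal{F}$, and our task is to show that $\varphi=0$.

\begin{lem}\label{lem:extendphi}
The functional $\varphi$ extends to the space $\mathcal{E}$ spanned by $F$ and the standard edges, so that $\varphi\geq0$ on $\cK\cap\mathcal{E}$ and $|\varphi(e)|\leq C\cost(e)$ for every standard edge $e$.
\end{lem}
\begin{proof}
For $z\in\mathcal{E}$ put $p(z)=\inf\{\varphi(z')\mid z'\in\mathcal{F},\ z\preceq z'\}$. This set is non-empty by Proposition~\ref{prop:cost}.
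It is bounded below, because $z\preceq z'$ and $-z\preceq z''$ imply $\varphi(z')\geq-\varphi(z'')$.
The function $p$ is sublinear and equals $\varphi$ on $\mathcal{F}$, so the Hahn--Banach Theorem gives an extension with $\varphi\leq p$.
If $z\in\cK$ then $-z\preceq0$, so $\varphi(z)\geq0$. The bound follows from Proposition~\ref{prop:cost}, applied to $e$ and $\bar e$.
\end{proof}

\subsection{The Haar weights}

Call a connection \emph{good} if its drift has norm less than $\epsilon_1/2$.
Call a triangle \emph{good} if its sides are good and it is $\epsilon_0/2$-regular, with its centres at distance less than $9$ from $gK_0$. These are open conditions.

Let $\ell$ be a large integer. Choose $\eta=\eta(\ell)$ tending to $0$ so slowly that $1/\eta\leq\ell$ and $C(\eta)\leq\ell$.

\begin{defn}(Random vertices and edges)\\
Given a frame $u$, choose $o\in B_\eta$ at random, using a smooth bump function of scale $\eta$.
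Let $J_u$ be the $\eta$-extension of $ua_\ell o$ given by Lemma~\ref{lem:extension}, and let $T_u$ be its time parameter.
For a good connection put
\[
\Phi(u,v,\sigma)=\mathbb{E}\,\varphi\Big(J_u,\ J_v,\ \langle\sigma\rangle+\tfrac12(T_u-T_v)\Big).
\]
Here the choices for $u$ and $v$ are independent, and $\langle\sigma\rangle$ is $\sigma$ rounded towards zero in $\frac12\Z$.
\end{defn}

In what follows, connections and triangles range over the left $G$-translates of a compact set, and $\ell$ is large in terms of that set.
By (\ref{straighten}), $J_u$ is an $O(\eta)$-extension of $u$. So by Remark~\ref{remk:extension} the random edge is standard, and its centre is within $1/2+o(1)$ of the original centre.
Thus $\Phi$ is defined. It is Borel, $\Gamma$-invariant, and odd under reversal.

If we choose random vertices independently at the three corners of a good triangle $\tau$, then we obtain a piece by Lemma~\ref{lem:filling}. Taking expectations gives
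\begin{equation}\label{positive}
\Phi(\partial\tau)\geq0.
\end{equation}
By Remark~\ref{remk:extension} and Lemmas~\ref{lem:extension} and~\ref{lem:extendphi}, every value in the expectation defining $\Phi$ is at most
\begin{equation}\label{valuebound}
C\ell\int_0^\ell\big(V(ua_t)+V(va_t)\big)\,dt
\end{equation}
in absolute value. Since $V$ is integrable and Haar measure is invariant, we can define the \emph{Haar average}
\[
\overline\Phi(u,v,\sigma)=\int_X\Phi(gu,gv,\sigma)\,dg.
\]
It is odd, and it is invariant under the whole of $G$.

\begin{prop}\label{prop:Haar}
$\overline\Phi\to0$ as $\ell\to\infty$, uniformly on compact sets of good connections.
\end{prop}
\begin{proof}
Replace $u$ by $un$, where $n\in N$ is bounded. Then $una_\ell=ua_\ell\,(a_{-\ell}na_\ell)$, and the last factor is within $Ce^{-\ell}$ of $1$.
So the law of $(J_u,T_u)$ changes by at most $Ce^{-\ell}/\eta$ in total variation.
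The Haar average of (\ref{valuebound}) is at most $C\ell^2$, so $\overline\Phi$ changes by at most $C\ell^3e^{-\ell}$. The same holds at $v$.

We may therefore make both offsets trivial. By $G$-invariance, a connection with arms $t_1,t_2$ and drift $\mu$ then has $\overline\Phi=f(t_1,t_2,\mu)+o(1)$, for a function $f$ that depends on $\ell$ and satisfies
\begin{equation}\label{odd}
f(t_2,t_1,\mu^*)=-f(t_1,t_2,\mu).
\end{equation}
Put $f_0(t)=f(t,0,0)$, so that $f_0(0)=0$.

Take the frames from Lemma~\ref{lem:onedrift}. Move them along the flow so that the three connections have lengths $t_1+t_2$, $t_2$ and $t_1$.
For $|s|\leq1$, give them the arms $(t_1+s,t_2-s)$, $(t_2,0)$ and $(0,t_1)$.
When $s=0$ the two arms at each corner are equal, so each centre is close to the foot of the perpendicular from the opposite ideal vertex. Hence the triangle is good for all $|s|\leq1$.
Averaging (\ref{positive}) gives
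\[
f(t_1+s,t_2-s,\mu)\geq f_0(t_1)-f_0(t_2)-o(1).
\]
By (\ref{odd}), the same inequality for $(t_2,t_1,-s,\mu^*)$ is the reverse inequality. So
\begin{equation}\label{fformula}
f(t_1+s,t_2-s,\mu)=f_0(t_1)-f_0(t_2)+o(1).
\end{equation}
Computing $f(t+s,t-s,0)$ from (\ref{fformula}) in two ways shows that $f_0(t+s)-f_0(t-s)=o(1)$.
So $f_0\to0$ uniformly on bounded intervals, and the proposition follows from (\ref{fformula}).
\end{proof}

We next turn this statement about averages into one about each individual triangle. This is where the product form of the weights matters.

\begin{cor}\label{cor:local}
Let $\tau$ be a good triangle, and let $\mathcal{O}$ be a sufficiently small ball about $1\in G$.
Let $\Psi(u,v,\sigma)$ be the average of $\Phi(uo,vo',\sigma)$ over $o,o'\in\mathcal{O}$. Then $\Psi(\partial\tau)\to0$ as $\ell\to\infty$.
\end{cor}
\begin{proof}
The number $\Psi(\partial\tau)$ is the average of $\Phi(\partial\tau')$, where $\tau'$ is obtained by moving the three corners of $\tau$ independently by elements of $\mathcal{O}$.
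These triangles lie in a compact set of good triangles.
Write $\tau'=g\tau''$, where the first corner of $\tau''$ is $1$. Then Haar measure on $G^3$ becomes $dg\,d\tau''$, and both variables range over compact sets.
The integrand is non-negative by (\ref{positive}), so we may enlarge the range of $g$ to all of $X$. This gives
\[
0\leq\Psi(\partial\tau)\leq C\sup_{\tau''}\overline\Phi(\partial\tau''),
\]
with $C$ independent of $\ell$. Now apply Proposition~\ref{prop:Haar}.
\end{proof}

\subsection{Closed paths of connections}

\begin{lem}\label{lem:homology}
Let $(u_0,u_1),\dots,(u_{k-1},u_k)$ be good connections with $u_k\in\Gamma u_0$.
Modulo $\Gamma$ and the relation $\bar e=-e$, their sum is a finite real combination of boundaries of good triangles.
\end{lem}
\begin{proof}
Let $\mathcal{H}$ be the real vector space spanned by the good connections, modulo $\Gamma$, reversal, and boundaries of good triangles.
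By Lemma~\ref{lem:onedrift}, every good connection is a side of a good triangle, which stays good if we move the centre of that side by at most $1$.
So the class of $(u,v,\sigma)$ in $\mathcal{H}$ is independent of $\sigma$. Denote it by $[u,v]$.

Let $\lk(u)$ be the set of frames joined to $u$ by a good connection.
It equals $uN\iota A\exp(\fm_0)N$ for a ball $\fm_0\subset\fm$, so it is open and path connected. These sets cover $G$.

\medskip
\noindent\underline{Claim:} For any frames $z$ and $z'$, the function $u\mapsto[u,z]-[u,z']$ is locally constant on $\lk(z)\cap\lk(z')$.

\smallskip
\noindent\underline{Proof:} Fix $u$. For $z,z'\in\lk(u)$, write $z\sim z'$ if the function is constant near $u$. This is an equivalence relation.
If $u,z,z'$ span a good triangle then $z\sim z'$, because near $u$ the function equals $[z',z]$.
Every $z\in\lk(u)$ lies in such a triangle, and all frames near $z$ span a good triangle with the same $u$ and $z'$.
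So the equivalence classes are open. As $\lk(u)$ is connected, there is only one. \hfill$\blacksquare$

\medskip
Given a path in $G$, cut it into subpaths that each lie in some $\lk(z)$. Assign the value $[u,z]+[z,u']$ to a subpath from $u$ to $u'$, and take the sum.
By the claim, the result does not depend on the choices. It is additive and $\Gamma$-invariant.
It is also invariant under homotopies that fix the endpoints, since we can cut a homotopy into squares that each lie in one $\lk(z)$.
So we obtain a homomorphism $\pi_1X\to\mathcal{H}$.

The group $\pi_1X$ is a lattice in the universal cover of $G$. That cover has property (T), so $\pi_1X$ has finite abelianisation \cite[Chapter 1]{BHV}. The homomorphism is therefore zero.

Finally, choose $z_i$ so that $u_{i-1},u_i,z_i$ span a good triangle, and join $u_{i-1}$ to $u_i$ by a path in $\lk(z_i)$. This path has value $[u_{i-1},u_i]$.
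Together these paths project to a loop in $X$, so $\sum_i[u_{i-1},u_i]=0$.
\end{proof}

\subsection{The functional vanishes}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Let $e\in F$. We may write $e=(c_0,\gamma_1c_0)$ with $\gamma_1\in\Gamma$. We will trade $e$ for a closed path whose vertices are all random.

Take the comb on $e$, which trades it for the path (\ref{combpath}). To remove the first and last connections of that path we go once around $\cC$. Put
\[
y_0=w_{k_-},\qquad y_j=c_j\iota\quad(0<j<q),\qquad y_q=\gamma\gamma_1^{-1}w_{k_+}.
\]
The connections $(y_0,c_0)$ and $(y_q,c_q)$ come from the comb, since $c_q=\gamma c_0$. Give the other connections $(y_j,c_j)$ an arm of $40$ at $c_j$, and centre $(y_{j+1},y_j)$ as close as possible to $b(j)$.
Add to (\ref{combpath}) the sums
\begin{equation}\label{tiles}
(y_j,c_j)+(c_{j+1},y_{j+1})+(y_{j+1},y_j),\qquad 0\leq j<q.
\end{equation}
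Modulo $\Gamma$, every connection that ends at a vertex cancels. What remains is
\[
z=\sum_{k_-\leq k<k_+}(w_k,w_{k+1})+\sum_{0\leq j<q}(y_{j+1},y_j).
\]
This is a closed path modulo $\Gamma$. Its connections have drift $O(\delta)$, by Lemma~\ref{lem:comb} and the model in Lemma~\ref{lem:filling}(2), so they are good.
By Lemma~\ref{lem:homology}, $z$ is a finite combination of boundaries of good triangles.
Choose $\mathcal{O}\subset B_\delta$ small enough for Corollary~\ref{cor:local} to apply to all of them. Then $\Psi(z)\to0$.

Now move each of the frames $w_k$ and $y_1,\dots,y_{q-1}$ by a uniform element of $\mathcal{O}$, and replace it by its random vertex. Make all of these choices independently, and let $y_0$ and $y_q$ follow $w_{k_-}$ and $w_{k_+}$.
Centre the sides of $z$ as in the definition of $\Phi$, and round the other centres in any way.
For large $\ell$, Lemma~\ref{lem:comb} and Remark~\ref{remk:extension} show that every outcome turns the triangles of the comb into pieces, and the sums (\ref{tiles}) into boundaries of tiles.
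So $e\preceq z'$, where $z'$ is the random chain of standard edges coming from $z$.
Taking expectations,
\[
\varphi(e)\leq\mathbb{E}\,\varphi(z')=\Psi(z)\longrightarrow0.
\]
Hence $\varphi(e)\leq0$ for all $e\in F$. Since $F$ is closed under reversal, $\varphi$ vanishes on $\mathcal{F}$, as required.
\end{proof}

\bigskip
\section{A closed surface}\label{sec:closed}

\subsection{Surfaces bounded by $\cC$}

\begin{prop}\label{prop:bounding}
There is a compact connected $\epsilon$-surface $\Sigma_+\to\Gamma\backslash Y$, with negative Euler characteristic, whose boundary components cover $\cC$ with positive degrees and whose fundamental group has Zariski dense image.
\end{prop}
\begin{proof}
We first make a polygon that will force Zariski density.
Take $2^m\geq\dim\fg$, and triangulate the ideal polygon with vertices $y\in2^{-m}\Z\cap[0,1]$ by bisection. Put the frame $x_y=\exp(y\se)\iota a_{m\log2}$ at the vertex $y$.
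If we replace these frames by any $\delta^2$-extensions $\gamma_yc_0$, then, as in Proposition~\ref{prop:cost}, we get a disc $\Delta$ made of pieces whose edges are standard.

The element $\gamma$ has infinite order, so the Lie algebra of the Zariski closure of $\langle\gamma\rangle$ contains some $Z\neq0$. We claim that the $\gamma_y$ can be chosen so that the vectors $\Ad(\gamma_y)Z$ span $\fg$.
Since $\fg$ is simple, the images of a non-zero vector under a non-empty open subset of $G$ span $\fg$.
So there is $o'$ close to $1$ such that $\Ad(o'c_0^{-1})Z$ has a non-zero component $Z'$ in the top eigenspace of $\operatorname{ad}\sh$.
Given a proper subspace of $\fg$, there is also $o$ close to $1$ such that $\Ad(x_yo)Z'$ lies outside it.

By mixing, there are $\gamma_y\in\Gamma$ with $\gamma_yc_0=x_yo_1a_To_2$, where $T$ is as large as we like and $(o_1,o_2)$ is as close as we like to $(o,o')$.
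These vertices are $\delta^2$-extensions by (\ref{straighten}). The direction of $\Ad(\gamma_y)Z$ tends to that of $\Ad(x_yo)Z'$, so it eventually leaves the subspace.
Choosing the $\gamma_y$ one at a time proves the claim.

By Theorem~\ref{thm:solve} we have $-\partial\Delta\in\cK$. So the Gluing Equations (\ref{gluing}) have a solution that is positive on the pieces of $\Delta$.
The equations have integer coefficients, so there is an integer solution with the same support, which we may multiply by any positive integer.
Take $\omega(\Pi)$ copies of each piece $\Pi$. Assemble one copy of $\Delta$, and glue the remaining edges in pairs, matching each with a copy of its reverse.

Two glued pieces lie on opposite sides of their common arc, so the result is an $\epsilon$-surface in $\Gamma\backslash Y$.
Its boundary consists of positively directed segments of $\cC$ placed end to end, so each boundary component covers $\cC$.
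Let $\Sigma_+$ be the component containing $\Delta$. If it has $k$ hexagons then $\chi(\Sigma_+)=-k/2$.
The image of $\pi_1\Sigma_+$, based in $\Delta$, contains a positive power of each $\gamma_y\gamma\gamma_y^{-1}$.
So the Lie algebra of its Zariski closure contains all the $\Ad(\gamma_y)Z$, and is therefore $\fg$.
\end{proof}

\subsection{Matching the boundaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\epsilon$ is small. Apply Proposition~\ref{prop:bounding} to $\cC$ and to its reverse, obtaining surfaces $\Sigma_+$ and $\Sigma_-$ that lie on the left and on the right of $\cC$.
Let $d_i$ be the degrees of their boundary components, and let $d$ be a large common multiple.

Cap the $i$th boundary component with a disc containing a cone point of order $d/d_i$. This gives two hyperbolic orbifolds, which have finite covers that are surfaces.
Removing the preimages of the discs, we get finite covers of $\Sigma_\pm$ in which every boundary component has degree $d$ over $\cC$.
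Take copies of these two covers so that there are equally many boundary components on each side, and glue them in pairs, compatibly with the maps to $\R/q\Z$.

Any component $\Sigma$ of the result is a closed $\epsilon$-surface. It contains a finite cover of $\Sigma_+$, so the image of $\pi_1\Sigma$ is Zariski dense.
Proposition~\ref{prop:localglobal} gives the remaining conclusions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hitchin} and Theorem~\ref{thm:sample}]
Pass to a torsion-free subgroup of finite index.
A principal subgroup of $G$ is isomorphic to $\PSL(2,\R)$ and has trivial centraliser. The largest irreducible summand of $\fg$ has dimension $2h-1$, where $h$ is the Coxeter number \cite{Kostant}.
In rank at least two we have $h\geq4$ unless $G=\SL(3,\R)$.
So Theorem~\ref{thm:main} applies to every lattice except the non-uniform lattices of $\SL(3,\R)$. Those are known to contain Zariski dense Hitchin subgroups, as are the non-uniform lattices of $\SL(p,\R)$ for every odd prime $p$ \cite{Aud1}. This proves the corollary.

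Hitchin representations lift from the adjoint groups to $\SL(n,\R)$ and $\Sp(2k,\R)$, and the centres of these groups consist of integer matrices. Theorem~\ref{thm:sample} follows.
\end{proof}

\bigskip
\section{A counterexample for other subgroups}\label{sec:counter}

The definition of an $\epsilon$-surface makes sense for any subgroup $H$ that is locally isomorphic to $\SL(2,\R)$. In that generality the conclusion of Theorem~\ref{thm:main} is false.
Let $G=\mathrm{PSU}(p,q)$ with $2\leq p<q$, and let $H$ be the image of the diagonal subgroup of $\mathrm{SU}(1,1)^p$. Its centraliser has positive dimension.

\begin{prop}
For this $H$, for small $\epsilon$, and for any torsion-free lattice $\Gamma\leqslant G$, no closed $\epsilon$-surface of genus at least two in $\Gamma\backslash G/K_0$ has Zariski dense fundamental group.
\end{prop}
\begin{proof}
The K\"ahler form of $G/K$ is a multiple of the curvature of the line bundle given by a character of $K$.
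The pullback of this bundle to $\Gamma\backslash G/K_0$ and the tangent bundle of the foliation both come from characters of the circle $K_0$. So their real Chern classes are proportional, with a ratio that depends only on $H$.
Along an $\epsilon$-surface $\Sigma$, the tangent bundle of the foliation has Euler number $\chi(\Sigma)$.

The ratio of the Toledo invariant to the Euler characteristic is therefore the same for $\Sigma$ as for a closed surface group in $H$, and for the latter it is maximal.
By a theorem of Burger, Iozzi and Wienhard \cite{BIW}, a maximal representation preserves a subdomain of tube type. Since $p<q$, it is not Zariski dense.
\end{proof}

\bigskip
\end{document}
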